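\documentclass[oneside,10pt,DIV=15]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Nn}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Ll}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Mor}{\mathrm{Mor}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{The sharp integrability threshold for partial regularity of weakly harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

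\begin{abstract}
\noindent
We determine how much integrability of the gradient can replace the monotonicity formula in the regularity theory of harmonic maps. In every dimension $m\ge3$ the critical exponent is $3$.\\
For an open set of target metrics we construct nowhere continuous weakly harmonic maps whose gradient belongs to $L^p$ for all $p<3$, misses weak $L^3$ by an arbitrarily slowly growing factor, and lies in the Morrey space of the $\eps$-regularity theorem.\\
Conversely, for every closed target, a weakly harmonic map on a three-dimensional domain with gradient in weak $L^3$ has only finitely many singular points, and we give the optimal bound for their number. Neither smallness nor stationarity is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $D\subset\R^m$ be open and bounded, and let $\Nn\subset\R^N$ be a smooth closed manifold. A weakly harmonic map $u\in W^{1,2}(D,\Nn)$ solves a system
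\begin{equation}\label{eq:antisym}
 \Delta u=\Omega\cdot\nabla u,\qquad \Omega_{ik}=-\Omega_{ki},\qquad |\Omega|\lesssim|\nabla u|.
\end{equation}
For $m=2$, Rivi\`ere \cite{Riv07} showed that this structure alone implies continuity, which contains H\'elein's theorem \cite{Hel91}. For $m\ge3$ it yields an $\eps$-regularity theorem. By the work of Evans \cite{Eva91}, Bethuel \cite{Bet93}, and Rivi\`ere and Struwe \cite{RS08}, the map $u$ is smooth if
\begin{equation}\label{eq:morrey}
 \|\nabla u\|_{\Mor}^2:=\sup_{x,\rho}\ \rho^{2-m}\int_{B_\rho(x)\cap D}|\nabla u|^2
\end{equation}
is small. Schikorra \cite{Sch12} derived this result and its non-local counterparts from a single theorem. He also pointed to the difficulty in applying such theorems above the critical dimension: smallness is required at all scales, and for this one relies on a monotonicity formula.

Such a formula holds if $u$ is \emph{stationary}, that is, if its stress tensor
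\[
 T(u)_{\alpha\beta}:=\tfrac12|\nabla u|^2\delta_{\alpha\beta}-\partial_\alpha u\cdot\partial_\beta u
\]
is divergence free. In that case $\mathcal H^{m-2}(\sing u)=0$ \cite{Bet93}, and Jiang, Li and Yu \cite{JLY26} have recently shown that the dimension $m-2$ is attained. Without stationarity there are Rivi\`ere's nowhere continuous weakly harmonic maps in $W^{1,2}(B^3,\Sp^2)$ \cite{Riv95}.

It is then natural to ask which a priori bound on $\nabla u$ can replace the monotonicity formula. It is an elementary observation that $\nabla u\in L^3$ implies stationarity. This condition, however, already excludes $x/|x|$, and the optimal integrability of energy minimizers is $\nabla u\in L^{3,\infty}_{loc}$ \cite{NV17}. We are not aware of a result for general targets, in either direction, when $\nabla u\in L^p$ with $2<p<3$, or when $\nabla u\in L^{3,\infty}$, or when \eqref{eq:morrey} is finite but large. Set
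\[
 \lambda_u(t):=t^3\,\big|\{x\in D:\ |\nabla u(x)|>t\}\big|,
\]
so that $\nabla u\in L^{3,\infty}(D)$ if and only if $\lambda_u$ is bounded. Our main theorem shows that no weaker bound on $\lambda_u$ guarantees even one regular point.

\begin{theorem}\label{th:main}
On every closed manifold $\Nn$ of dimension $n\ge11$ there is a non-empty $C^\infty$-open set of Riemannian metrics with the following property. Let $K\subset\overline{B_1}\subset\R^3$ be compact, and let $\omega:(0,\infty)\to(0,\infty)$ be non-decreasing and unbounded, with $\inf\omega>0$. Then there is a weakly harmonic map $u\in W^{1,2}(B_2,\Nn)$ which is essentially discontinuous at every point of $K$, has only isolated singular points outside $K$, and satisfies
\[
 \lambda_u(t)\le\omega(t)\quad\text{for all }t>0,\qquad \|\nabla u\|_{\Mor}<\infty.
\]
\end{theorem}

The next two theorems hold for every closed target. The first one slightly sharpens the observation on $L^3$ made above.

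\begin{theorem}\label{th:stationary}
Let $m\ge3$ and let $u\in W^{1,2}(D,\Nn)$ be weakly harmonic. If $\lambda_u(t)\to0$ as $t\to\infty$, then $u$ is stationary. In particular $\mathcal H^{m-2}(\sing u)=0$.
\end{theorem}

At the endpoint $L^{3,\infty}$ stationarity does fail. In dimension three, partial regularity survives nonetheless. Let
\[
 c_{\Nn}:=\inf\Big\{\frac13\int_{\Sp^2}|\nabla\Phi|^3:\ \Phi:\Sp^2\to\Nn\text{ harmonic and non-constant}\Big\}\in(0,\infty].
\]

\begin{theorem}\label{th:finite}
Let $m=3$ and let $u\in W^{1,2}(D,\Nn)$ be weakly harmonic with $\nabla u\in L^{3,\infty}(D)$. Then $u$ is smooth outside a finite set, and
\[
 \#\sing u\le c_{\Nn}^{-1}\ \liminf_{t\to\infty}\lambda_u(t).
\]
\end{theorem}

We note some consequences.

Take $K=\overline{B_1}$ and $\omega(t)=\eps\log(2+t)$ in Theorem~\ref{th:main}, and add $m-3$ dummy variables. This gives nowhere continuous weakly harmonic maps on $B^m$ which belong to $W^{1,p}$ for all $p<3$, and hence to $W^{2,q}_{loc}$ for all $q<\frac32$. Thus, \emph{for every $m\ge3$, weakly harmonic maps of class $W^{1,p}$ are partially regular for all closed targets if and only if $p\ge3$.} Since the set of metrics is open, it contains real-analytic ones.

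The same maps show that smallness of the potential in \cite{RS08,Sch12} cannot be weakened to finiteness of its Morrey norm. This is so even for harmonic maps of arbitrarily small energy, and even if one asks for only one point of continuity.

The maps $\Phi(x/|x|)$ show that the constant in Theorem~\ref{th:finite} is optimal. For round spheres of dimension at least two, $c_{\Nn}=\frac{8\sqrt2}{3}\pi$, because $\int|\nabla\Phi|^2\ge8\pi$. If $\Nn$ carries no non-constant harmonic two-sphere, the theorem says that $u$ is smooth.

Two questions are not settled here. In contrast to \cite{Riv95}, our construction does not reach the round sphere as a target (nor does it prescribe boundary values). Also, we do not know whether boundedness of $\lambda_u$ implies partial regularity when $m\ge4$.\\

We now outline the proofs. For Theorems~\ref{th:stationary} and \ref{th:finite} we estimate $\dv T(u)$ by a commutator, as Constantin, E and Titi \cite{CET94} did for the energy flux of the Euler equations. At the endpoint, $\dv T(u)$ turns out to be a purely atomic measure, and each atom carries a definite amount of energy at all small scales. A finiteness theorem in weak $L^3$ is known for Leray--Hopf solutions of the Navier--Stokes equations \cite{CWY16}.

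For Theorem~\ref{th:main} we insert singularities successively, as in \cite{Riv95}. The dipoles used there are thin tubes, and they depend on a non-vanishing gradient of the surrounding map. We use instead entire solutions of fixed shape, which contribute only $s^{3-p}$ to $\int|\nabla u|^p$ when scaled to size $s$.

We work with a metric $g$ on $\R^n$. A harmonic map is \emph{conical} if it has finitely many singular points and is asymptotic at each of them to the cone over a strictly stable harmonic sphere. It is \emph{non-degenerate} if the linearized equation is uniquely solvable. The precise definitions are given at the end of this section. A \emph{core} is a non-degenerate conical harmonic map $U:\R^3\to(\R^n,g)$ with $\emptyset\ne\sing U\subset B_1$ and $U=O(|x|^{-1})$ at infinity. Its \emph{charge} is
\[
 q(U):=\int_{\R^3}\Delta U\in\R^n.
\]
We call $g$ \emph{admissible} if there are cores $U_0,\dots,U_n$ whose charges are the vertices of a simplex with $0$ in its interior.

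\begin{theorem}\label{th:cores}
For $n\ge11$ there is an admissible metric $g_*$ on $\R^n$. Every sufficiently $C^\infty$-small perturbation of $g_*$ with support in a given ball is admissible, with cores uniformly close to those of $g_*$.
\end{theorem}

Each of our cores has four singular points. We first construct its stress tensor, then the map, and finally the metric. Adapting the target to a given map is an idea used, for other purposes, in \cite{Whi92,JLY26}. The closest relative of a core that we know is Ziener's weakly harmonic map $B^3\to\Sp^2$ with constant trace \cite{Zie26}, obtained in $W^{1,2}$ from a minimization with four prescribed singularities.

\begin{theorem}\label{th:insert}
Let $g$ be admissible, and let $\ell$ be an upper bound for $\dist_g(0,\cdot)$ on the Euclidean ball of radius $1+\max_j\|U_j\|_\infty$ about $0$. There is $C_0$ with the following property. Let $v$ be a non-degenerate conical harmonic map on a ball $D\subset\R^3$, with $\dist_g(0,v)\le\ell'$ for some $\ell'\in[\ell,\ell+1]$. Let $x_0\in D\setminus\sing v$ and $\eps>0$. Then for all small $s>0$ there is a conical harmonic map $u_s$ on $D$ such that
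\begin{itemize}
\item[(a)] $\dist_g(0,u_s)\le\ell'+\eps$;
\item[(b)] $\sing u_s\subset\sing v\cup B_{2s}(x_0)$ and $\osc_{B_{2s}(x_0)}u_s\ge 1/C_0$;
\item[(c)] as $s\to0$, we have $u_s\to v$ in $W^{1,2}(D)$ and uniformly outside every neighbourhood of $x_0$, and $\nabla(u_s-v)$ stays bounded in $L^{3,\infty}(D)$;
\item[(d)] $\limsup_{s\to0}\|\nabla u_s\|_{\Mor}\le\max\{C_0,\|\nabla v\|_{\Mor}\}$.
\end{itemize}
\end{theorem}

A core can only be attached where the map is close to $0$. We therefore first pull $v$ from $v(x_0)$ to $0$ along a geodesic $\gamma$, by means of a spike $\gamma(s/|x-x_0|)$. The spike is harmonic except for a source at its tip. We then replace this source by a fine cloud of cores with the same charge density. The cloud acts like the ``strange term'' of Cioranescu and Murat \cite{CM82}. The scales are coupled by an inner--outer scheme, cf.\ \cite{DPW20}. The linear theory at conical points is of the type developed in \cite{CHS84,HM92}, and we include it in Appendix~\ref{s:linear}.

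\paragraph*{Notation}
We write $\jp x:=1+|x|$ and $\theta_a:=(x-a)/|x-a|$, and $\osc$ denotes the essential oscillation. We fix $\zeta\in C_0^\infty(B_1,[0,1])$ with $\zeta=1$ on $B_{1/2}$, and set $\zeta_R:=\zeta(\cdot/R)$.

From Section~\ref{s:cores} on, $D$ is a ball in $\R^3$ or all of $\R^3$. The target is $\R^n$ with a smooth metric $g$ that is Euclidean outside a compact set. Norms are Euclidean unless they carry the subscript $g$. With the Christoffel symbols $\Gamma$ of $g$, the tension field is
\[
 \tau(u)=\Delta u+\G(u),\qquad \G(u):=\Gamma(u)(\partial_\alpha u,\partial_\alpha u).
\]
For smooth $u$ we have $T(u)=\frac12|\nabla u|_g^2I-u^*g$ and $\dv T(u)=-g(\tau(u),\nabla u)$.

A harmonic embedding $\Phi:\Sp^2\to(\R^n,g)$ is \emph{strictly stable} if its second variation is non-negative and vanishes only on the fields $d\Phi(\xi)$, where $\xi$ runs through the six-dimensional space of conformal vector fields. We write $e^\xi$ for the time-one flow of $\xi$.

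For a finite set $S\subset D$ let $r:=\min\{1,\dist(\cdot,S)\}$, with $r\equiv1$ if $S=\emptyset$. For $a\in S$ let $\eta_a$ be cutoff functions with small disjoint supports, equal to $1$ near $a$. Given $\mu\in(0,1)$, the Banach spaces $Y\subset L^\infty_{loc}(D\setminus S,\R^n)$ and $X\subset C^1(\overline D\setminus S,\R^n)$ are defined by
\[
 \|f\|_Y:=\big\|r^{2-\mu}\jp x^{13/4}f\big\|_\infty,\qquad
 \|\psi\|_X:=\big\|r^{-\mu}\jp x\big(|\psi|+r\jp x|\nabla\psi|\big)\big\|_\infty+\|\Delta\psi\|_Y .
\]
Let $X_0$ consist of those $\psi\in X$ which vanish on $\partial D$. A map $u$ is \emph{conical} if $u-\sum_a\eta_a\Phi_a(\theta_a)\in X$ for some $S$, some $\mu$ and some strictly stable $\Phi_a$. The nearby conical maps are
\begin{equation}\label{eq:chart}
 u^z:=u+\sum_{a\in S}\eta_a\,(\Phi_a\circ e^{\xi_a}-\Phi_a)(\theta_a)+\psi,\qquad z=(\xi,\psi)\in\Zz:=\R^{6\#S}\times X_0 .
\end{equation}
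Since the cones $\Phi_a\circ e^{\xi_a}(\theta_a)$ are harmonic, Taylor's formula shows that $z\mapsto\tau(u^z)$ is a smooth map $\Zz\to Y$. We call $u$ \emph{harmonic} if $\tau(u)=0$ on $D\setminus S$. Then $u$ is smooth on $D\setminus S$, and weakly harmonic on $D$ because points have zero capacity. It is \emph{non-degenerate} if, for some $\mu$, the derivative of $z\mapsto\tau(u^z)$ at $0$ is an isomorphism.

\section{The stress tensor in weak \texorpdfstring{$L^3$}{L3}: Proof of Theorems~\ref{th:stationary} and \ref{th:finite}}\label{s:rigid}
In this section $u:D\to\Nn\subset\R^N$ is weakly harmonic and $\lambda_u$ is bounded. Extend $\nabla u$ by zero, and let $G^2$ be the Hardy--Littlewood maximal function of $|\nabla u|^2$. For $h>0$ set
\[
 e_h(x):=h\Big(\fint_{B_{2h}(x)}|\nabla u|^2\Big)^{1/2}\le hG(x),\qquad \nu_h:=h^{-1}G^2\min\{1,hG\}^{3/2}.
\]
We write $(\cdot)_h$ for convolution with an even mollifier supported in $B_h$.

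\begin{lemma}\label{la:comm}
The norms $\|\nu_h\|_1$ are bounded, and they tend to $0$ with $h$ if $\lambda_u(t)\to0$ as $t\to\infty$. For $\varphi\in C_0^\infty(D,\R^m)$ and small $h$,
\begin{equation}\label{eq:comm}
 \Big|\int T(u_h):\nabla\varphi\Big|\lesssim\|\varphi\|_\infty\int_{\{\dist(\cdot,\supp\varphi)\le h\}}\min\{1,e_h\}^{1/2}\ \nu_h .
\end{equation}
\end{lemma}
\begin{proof}
The weak type inequality for the maximal function gives
\[
 t^3|\{G>t\}|\lesssim t\int_{\{|\nabla u|>t/2\}}|\nabla u|^2\lesssim\sup_{t'\ge t/2}\lambda_u(t').
\]
By the layer cake formula,
\[
 \|\nu_h\|_1\lesssim\int_0^\infty\min\{t^{-1/2},t^{-2}\}\ (t/h)^3\,|\{G>t/h\}|\,dt .
\]
The first claim follows by dominated convergence.

The integral on the left of \eqref{eq:comm} equals $\int\Delta u\cdot\Psi$, where $\Psi:=(\varphi^\alpha\partial_\alpha u_h)_h$. Assume $\|\varphi\|_\infty\le1$. Then $\Psi(x)=\int k^\alpha(x,y)\,\partial_\alpha u(y)\,dy$ with scalar kernels $|k^\alpha|\lesssim h^{-m}\mathbf 1_{|x-y|<2h}$. Since moreover $|\nabla u_h|\lesssim h^{-1}$, we get $|\Psi|\lesssim h^{-1}\min\{1,e_h\}$.

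The vector $\Delta u(x)$ is normal to $\Nn$ at $u(x)$ and bounded by $C|\nabla u(x)|^2$, whereas $\partial_\alpha u(y)$ is tangent at $u(y)$. Hence, for almost every $x$,
\[
 |\Delta u\cdot\Psi|(x)\lesssim G(x)^2\fint_{B_{2h}(x)}|u(x)-u(y)|\,|\nabla u(y)|\,dy\lesssim G(x)^3\,e_h(x).
\]
Here we used $\fint_{B_{2h}(x)}|u(x)-u(y)|^2dy\lesssim h^2G(x)^2$, which follows from Poincar\'e's inequality on dyadic balls. Altogether $|\Delta u\cdot\Psi|\lesssim h^{-1}G^2\min\{1,e_h,hGe_h\}$. As $e_h\le hG$, this is at most a constant times $\min\{1,e_h\}^{1/2}\nu_h$.
\end{proof}

Since $T(u_h)\to T(u)$ in $L^1_{loc}$, Lemma~\ref{la:comm} and \cite{Bet93} prove Theorem~\ref{th:stationary}. The lemma also shows that $F:=\dv T(u)$ is a finite measure whenever $\lambda_u$ is bounded.

From now on let $m=3$ and $\Theta_u(a,\rho):=\rho^{-1}\int_{B_\rho(a)}|\nabla u|^2$. The weak $L^3$ bound gives $\int_E|\nabla u|^2\le C|E|^{1/3}$ for every measurable $E$. Applying this to a union of balls, we find:
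\begin{equation}\label{eq:count}
 \text{at most $C\eps^{-3/2}$ disjoint balls $B_\rho(a)$ of equal radius satisfy $\Theta_u(a,\rho)\ge\eps$.}
\end{equation}

\paragraph*{The measure $F$ is purely atomic.}
Fix $\eps>0$. By \eqref{eq:count}, the set $\{e_h>\eps\}$ is covered by a bounded number of balls of radius $4h$. Along a sequence $h\to0$ their centres converge to a finite set $Z$. Using \eqref{eq:comm} for $\varphi$ supported in $D\setminus Z$, we get $|F|(D\setminus Z)\le C\eps^{1/2}$, with $C$ independent of $\eps$. Thus the non-atomic part of $F$ vanishes.

\paragraph*{Blow-ups.}
The maps $u(a+\rho\,\cdot)$ have gradients bounded in $L^{3,\infty}$. By the equation they are bounded in $W^{2,4/3}_{loc}$, hence precompact in $W^{1,2}_{loc}$. Every limit $U$ as $\rho\to0$ is thus weakly harmonic on $\R^3$, with $\nabla U\in L^{3,\infty}$. In three dimensions the rescaling preserves the mass of $F$, and $|F|(B_\rho(a)\setminus\{a\})\to0$. Therefore
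\begin{equation}\label{eq:atom}
 \dv T(U)=F(\{a\})\,\delta_0 .
\end{equation}

Now let $U$ be any weakly harmonic map on a ball about $0$ with $\nabla U\in L^{3,\infty}$ and $\dv T(U)=b\,\delta_0$. The radial fields $\eta(|x|)x$ vanish at $0$. Testing with them gives the usual identity
\[
 \Theta_U(0,\rho_2)-\Theta_U(0,\rho_1)=2\int_{B_{\rho_2}\setminus B_{\rho_1}}|x|^{-1}|\partial_{|x|}U|^2 .
\]
Consequently every blow-up of $U$ at $0$ is of the form $\Phi(x/|x|)$. Here $\Phi:\Sp^2\to\Nn$ is weakly harmonic, hence smooth \cite{Hel91}, and $\int_{\Sp^2}|\nabla\Phi|^2=\inf_\rho\Theta_U(0,\rho)$. If $b\neq0$, then $\Phi$ is non-constant, by \eqref{eq:atom} applied to $U$.

\paragraph*{Conclusion.}
There is $\eps_0=\eps_0(\Nn)>0$ with two properties. Non-constant harmonic spheres satisfy $\int|\nabla\Phi|^2\ge\eps_0$ \cite{SU81}. A map which is stationary harmonic on $B_\rho(a)$, with $\Theta(a,\rho)<\eps_0$, is smooth near $a$ \cite{Bet93}. By \eqref{eq:count} the set
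\[
 \Sigma:=\{a\in D:\ \liminf_{\rho\to0}\Theta_u(a,\rho)\ge\eps_0\}
\]
is finite. If $F(\{a\})\ne0$, the previous paragraph shows that $\Theta_U(0,1)\ge\eps_0$ for every blow-up $U$ of $u$ at $a$, so that $a\in\Sigma$. Hence $u$ is stationary on $D\setminus\Sigma$, and $\sing u=\Sigma$.

Near $a\in\Sigma$ the measure $F$ is a multiple of $\delta_a$. So all blow-ups of $u$ at $a$ are cones over non-constant harmonic spheres $\Phi_a$. Choose $t_k\to\infty$ realizing $\liminf\lambda_u$, such that the gradients of $u(a+\cdot/t_k)$ converge almost everywhere for each $a\in\Sigma$. By Fatou's lemma,
\[
 \lim_k\lambda_u(t_k)\ge\sum_{a\in\Sigma}\big|\{x:\ |\nabla\Phi_a|(x/|x|)>|x|\}\big|=\sum_{a\in\Sigma}\frac13\int_{\Sp^2}|\nabla\Phi_a|^3 .
\]
This proves Theorem~\ref{th:finite}.\qed

\section{Construction of the cores: Proof of Theorem~\ref{th:cores}}\label{s:cores}
Near infinity each core will be a copy of the embedding
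\[
 H:=\big(|x|^{-1},\ \nabla|x|^{-1},\ \nabla^2|x|^{-1}\big):\ \R^3\setminus\{0\}\to\R\oplus\R^3\oplus\R^5=\R^9,
\]
where $\R^5$ is the space of trace-free symmetric matrices. The map $H$ is harmonic and $O(3)$-equivariant.

\begin{lemma}\label{la:free}
If a smooth vector field $\xi$ satisfies $\Delta(\xi\cdot\nabla H)=0$ on a ball in $\R^3\setminus\{0\}$, then $\xi$ is the sum of a Killing field and a multiple of $x$.
\end{lemma}
\begin{proof}
Fix a point $x_1$ of the ball. Let $b:=\Delta\xi(x_1)$, and let $A$ be the trace-free symmetric part of $2\nabla\xi(x_1)$. The equation says that $(b\cdot\nabla+A:\nabla^2)|x|^{-1}$ vanishes at $x_1$ together with its first and second derivatives. This function is the Kelvin transform of the quadratic polynomial $-b\cdot x+3\,x\cdot Ax$. So the polynomial has a vanishing two-jet, and $b=0$, $A=0$. Thus $\xi$ is harmonic and conformal. Conformal fields satisfy $\Delta\xi=-\frac13\nabla\dv\xi$, so $\dv\xi$ is constant.
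\end{proof}

\subsection*{The stress tensor}
For a symmetric tensor $T$ put $\widehat T:=(\tr T)I-T$. Then $T(U)=T$ if and only if $U^*g=\widehat T$. If $T$ is positive (semi-)definite, so is $\widehat T$.

Let $S\subset B_{1/4}$ be the vertex set of a tetrahedron with $0$ in its interior, and let $\alpha_a$, $a\in S$, be the barycentric coordinates. Choose a smooth $\beta\ge0$ with compact support in the open tetrahedron, positive on a closed ball $\overline{B_\delta}$. Writing $x=a+\rho_a\theta_a$, set
\[
 T_0:=\sum_{a\in S}k_a(\rho_a,\theta_a)\,\frac{\theta_a\otimes\theta_a}{\rho_a^2},\qquad k_a(\rho,\theta):=\int_\rho^\infty(\beta\alpha_a)(a+t\theta)\,t^3\,dt .
\]
On $\R^3\setminus S$ this field is smooth, and
\[
 \dv T_0=\sum_a\rho_a^{-2}\,\partial_\rho k_a\ \theta_a=-\beta(x)\sum_a\alpha_a(x)(x-a)=0 .
\]
It is supported in the tetrahedron, positive semi-definite, and positive definite on $\overline{B_\delta}$. Near a vertex $a$ only the term with index $a$ is present, and there $k_a=k_a(0,\theta_a)$.

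An $O(3)$-invariant field $A(\rho)\,\theta\otimes\theta+B(\rho)(I-\theta\otimes\theta)$ is divergence free exactly if $B=(\rho^2A)'/(2\rho)$. Such fields can therefore be cut off by cutting off $A$. This gives two more divergence free fields. The first, $T_1$, is smooth on $\R^3$ and equals $T(H)$ outside $B_\delta$. The second, $T_2$, is smooth on $\R^3\setminus S$, is supported in small balls about the vertices, and equals $\rho_a^{-2}\theta_a\otimes\theta_a$ near $a$.

Let $T:=LT_0+T_1+\eps T_2$. Outside $B_\delta$ the tensor $\widehat{T_1}=H^*g_{\R^9}$ is positive definite, and $\widehat{T_2}\ge0$ outside a compact subset of $\R^3\setminus S$. Choosing first $L$ large and then $\eps>0$ small, we obtain
\begin{equation}\label{eq:T}
 \dv T=0\quad\text{and}\quad\widehat T>0\qquad\text{on }\R^3\setminus S .
\end{equation}
Moreover, with the positive functions $\kappa_a:=Lk_a(0,\cdot)+\eps$ on $\Sp^2$,
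\begin{equation}\label{eq:ends}
 \widehat T=H^*g_{\R^9}\quad\text{for }|x|\ge\tfrac12,\qquad
 \widehat T=\theta_a^*(\kappa_a\,g_{\Sp^2})+H^*g_{\R^9}\quad\text{near }a .
\end{equation}

\subsection*{The maps and the metric}
Choose linear isometric embeddings $O_0,\dots,O_n:\R^9\to\R^n$ such that the vectors $O_je_1$ are the vertices of a simplex with $0$ in its interior. The rotations which carry some point of one three-dimensional submanifold of $\R^n\setminus\{0\}$ into another such submanifold form a null set, since $n-1>6$. So we may assume that the images of the maps $O_jH$ are pairwise disjoint.

For each pair $(j,a)$ choose an embedded copy of $\Sp^2\times B^{n-2}$ in $\R^n$. We take these copies disjoint and far away from the sets $O_jH(\{|x|\ge\frac12\})$. Since $n\ge11$, we have $\R^9\subset\R^{n-2}$, and we can define
\[
 U_j(x):=O_jH(x)\quad\text{for large }|x|,\qquad
 U_j(x):=\big(\theta_a,\ H(x)-H(a)\big)\in\Sp^2\times B^{n-2}\quad\text{near }a .
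\]
In the polar coordinates $(\rho_a,\theta_a)$ the second formula is an embedding of $(-\delta',\delta')\times\Sp^2$ for small $\delta'$. Its restriction to $\rho_a=0$ is the sphere $\Phi_{j,a}(\theta):=(\theta,0)$.

Let $\Sigma$ be the manifold with boundary obtained from $\R^3\setminus S$ by adding the four spheres $\{\rho_a=0\}$. By the relative Whitney embedding theorem, the $U_j$ extend to proper embeddings $\Sigma\to\R^n\setminus\{0\}$ with disjoint images, such that $U_j=O_jH$ for $|x|\ge1$. The charges are $q(U_j)=-4\pi O_je_1$.

The conditions $U_j^*g=\widehat T$ are convex in $g$, and by \eqref{eq:T} they can be satisfied near any point of $\R^n$. Using \eqref{eq:ends} and a partition of unity, we find a metric $g'$ with $U_j^*g'=\widehat T$ for all $j$ which is
\begin{itemize}
\item Euclidean outside a compact set, and near $\{0\}\cup\bigcup_jU_j(\{|x|\ge2\})$;
\item equal to the product $\kappa_ag_{\Sp^2}+g_{\R^{n-2}}$ near the sphere $\Phi_{j,a}$.
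\end{itemize}
For this metric $U_j$ is harmonic for $|x|\ge2$. It is also harmonic near $S$, because conformal maps between surfaces are harmonic. Elsewhere its tension field is normal to $U_j(\Sigma)$, since $\dv T=0$. Under the conformal change $g_0:=e^{2\varphi}g'$ the tension field becomes
\[
 \tau_{g'}(U_j)+2\,d\varphi(\partial_\alpha U_j)\,\partial_\alpha U_j-|\nabla U_j|_{g'}^2\operatorname{grad}_{g'}\varphi .
\]
In tubular neighbourhoods we choose $\varphi$ with $\varphi=0$ and $\operatorname{grad}_{g'}\varphi=|\nabla U_j|_{g'}^{-2}\,\tau_{g'}(U_j)$ along each $U_j$. We take it supported close to the images of the supports of the $\tau_{g'}(U_j)$. Then all $U_j$ are $g_0$-harmonic, and $g_0$ keeps the two properties listed above.

\subsection*{Removing the Jacobi fields}
Let $\widetilde\Sigma_j$ be the image of $U_j$, extended to $\rho_a>-\delta'$, and fix $x_*$ with $|x_*|=3$. Set $b:=\sum_j\chi_j\dist_{g_0}(\cdot,\widetilde\Sigma_j)^2$. Here the cutoff $\chi_j\ge0$ is positive at $U_j(x_*)$ and on the spheres $\Phi_{j,a}$, and is supported in a small neighbourhood of these sets. Then $b$ is smooth, and $b$ and $db$ vanish along all $U_j$. So the maps $U_j$ and $\Phi_{j,a}$ are harmonic for all the metrics
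\[
 g_t:=(1+tb)\,g_0,\qquad t\ge0 .
\]

\paragraph*{The spheres.}
For $g_0$ the second variation of $\Phi_{j,a}$ in the direction $(\xi,c)$ is a positive multiple of $\int|\bar\partial\xi|^2$ plus $\int|\nabla c|^2$. It vanishes exactly if $\xi$ is conformal and $c$ is constant. For $g_t$ with $t>0$ a non-negative term is added, which vanishes only on fields tangent to $\widetilde\Sigma_j$. For constant $c$ this means $c\in\R\,dH(a)\theta$ for all $\theta\in\Sp^2$, so $c=0$. Thus $\Phi_{j,a}$ is strictly stable and $U_j$ is conical for $t>0$.

\paragraph*{The cores.}
Write $U=U_j$. Its second variation for $g_t$ is $Q_t=Q_0+tB$, where
\[
 B(\psi):=\frac12\int|\nabla U|_{g_0}^2\ \nabla^2b(\psi,\psi)\ge0 .
\]
By Hardy's inequality $B$ is bounded on $\dot H^1(\R^3)$. By Lemma~\ref{la:iso} it suffices to show that $\ker Q_t=0$ for all small $t>0$.

Otherwise there are $\psi_t\in\ker Q_t$ with $\|\nabla\psi_t\|_2=1$, converging weakly to some $\psi$ along a sequence $t\to0$. Then $\psi\in\ker Q_0$. Since $Q_0(\psi_t)\le0$, Lemma~\ref{la:garding} gives $\psi\ne0$. From $0=Q_t(\psi_t,\psi)=tB(\psi_t,\psi)$ we obtain $B(\psi)=0$. Hence $\psi=\xi\cdot\nabla U$ near $x_*$ for some vector field $\xi$.

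The metric $g_0$ is Euclidean near $U(x_*)$, so $\Delta\psi=0$ near $x_*$. By Lemma~\ref{la:free}, $\xi$ generates similarities of $\R^3$. Therefore $\xi\cdot\nabla U$ is a Jacobi field on all of $\R^3\setminus S$, and it coincides with $\psi$ by unique continuation \cite{Aro57}. By Hardy's inequality $\psi/\rho_a$ is square integrable near $a$, while the $\Sp^2$-component of $\psi$ is $\rho_a^{-1}(\xi-(\xi\cdot\theta_a)\theta_a)$. This forces $\xi(a)=0$. An affine field which vanishes at the four vertices is zero. So $\psi=0$, a contradiction.

Thus $g_*:=g_t$ is admissible for small $t>0$.

\subsection*{Nearby metrics}
Let $g$ be close to $g_*$. By the implicit function theorem, the $g$-energy has a critical point $\Phi_a^g$ near $\Phi_a=\Phi_{j,a}$ on a slice transversal to the M\"obius orbit. By conformal invariance $\Phi_a^g$ is harmonic. The M\"obius fields account for six zero eigenvalues of its Jacobi operator, and the other eigenvalues remain positive. So $\Phi_a^g$ is strictly stable. Now apply the implicit function theorem to
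\[
 \big((\xi,\psi),g\big)\mapsto\tau_g\Big(U_j+\sum_a\eta_a(\Phi_a^g\circ e^{\xi_a}-\Phi_a)(\theta_a)+\psi\Big)\in Y .
\]
We obtain conical $g$-harmonic maps which depend continuously on $g$, as do their linearizations and their charges. This proves Theorem~\ref{th:cores}.\qed

\section{Inserting singularities: Proof of Theorem~\ref{th:insert}}\label{s:insert}
We call a constant \emph{universal} if it depends only on $g$, on the cores and on $\ell$. We may assume $x_0=0$.

\subsection{Entire solutions in a slowly varying background}
We consider a solution $w_0$ on $\R^3$ of an equation $\tau(p+w)=F(w)$, in one of two situations.
\begin{itemize}
\item[(I)] $p=0$, $F=0$, and $w_0$ is a core with singular set $S$.
\item[(II)] $p\in\R^n$, $S=\emptyset$, $w_0\in X$, the map $F:X\to Y$ is affine and continuous, and the linearization of the equation at $w_0$ is an isomorphism $X\to Y$.
\end{itemize}
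For $V\in C^1(\overline{B_R},\R^n)$ put
\[
 [V]:=\sup_{B_R}\big(|V-p|+\jp y^{5/4}|\nabla V|\big).
\]

\begin{lemma}\label{la:background}
For every $\eps\in(0,1)$ there is $\delta>0$ such that for $R\ge1/\delta$, $[V]\le\delta$ and $\|k\|_Y\le\delta$ the equation
\begin{equation}\label{eq:inner}
 \Delta w+\zeta_R\,\big(\G(V+w)-\G(V)\big)=F(w)+k\qquad\text{on }\R^3\setminus S
\end{equation}
has a solution of the form $w=w_0^z-\sum_{a\in S}\eta_aV(a)$ with
\[
 \|z\|_{\Zz}+\|w-w_0\|_\infty+\|\Delta w-\Delta w_0\|_1\le\eps .
\]
For fixed $R$, the parameter $z$ depends continuously on $(V,k)$.
\end{lemma}
\begin{proof}
Let $\mathcal E(z)$ be the left-hand side of \eqref{eq:inner} minus $\tau(p+w_0^z)$. We claim that $\mathcal E$ and its derivative are $O(\delta^{3/4})$ in $Y$ on the unit ball of $\Zz$.

Near $a\in S$ we have $\Delta w=\Delta w_0^z$ and $V+w=w_0^z+V-V(a)$, with $|V-V(a)|+r|\nabla V|\lesssim\delta r$. Hence $|\mathcal E|\lesssim\delta r^{-1}$ there. On the rest of $B_2$ we have $|\mathcal E|\lesssim\delta$. For $|y|\ge2$ we have $w=w_0^z$ and $|w|+\jp y|\nabla w|\lesssim\jp y^{-1}$, and therefore
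\[
 |\mathcal E|\lesssim\zeta_R\big(|w||\nabla V|^2+|\nabla V||\nabla w|+|V-p||\nabla w|^2\big)+(1-\zeta_R)|\nabla w|^2\lesssim(\delta+R^{-3/4})\jp y^{-13/4}.
\]
Derivatives of $w$ with respect to $z$ obey the same pointwise bounds as $w$, so the same estimates hold for the derivative of $\mathcal E$. The lemma now follows from the contraction principle, because $z\mapsto\tau(p+w_0^z)-F(w_0^z)$ vanishes at $0$ and has an invertible derivative there.
\end{proof}

The solutions satisfy
\begin{equation}\label{eq:decay}
 |w|+r\jp y|\nabla w|\le C\jp y^{-1},\qquad\|\Delta w\|_1\le C,
\end{equation}
where $C$ depends only on the core in case (I), and only on $\|w_0\|_X$ in case (II). In particular $w$ is the Newton potential $\Delta^{-1}(\Delta w)$.

We apply the lemma to the cores, with $k=0$, and fix a universal $\delta_0\in(0,\frac18)$ with the following properties. Whenever $R\ge1/\delta_0$ and $[V]\le\delta_0$, the solution $w$ belonging to $U_j$ exists, and $|V+w-U_j|\le1$ on $B_R$. Moreover, for any such solutions $w^{(0)},\dots,w^{(n)}$, one for each core, the charges $q(w^{(j)})$ span a simplex in which all points of a fixed ball about $0$ have barycentric coordinates bounded below by a universal positive constant.

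\subsection{The spike}
Let $p:=v(0)$, and let $\gamma:[0,1]\to(\R^n,g)$ be a minimizing geodesic from $p$ to $0$. Its speed is at most $\ell+1$. So there is a universal $\kappa\in(0,\frac14)$ with $|\gamma|\le\delta_0/4$ on $[1-2\kappa,1]$. Fix a smooth function $\chi$ with $\chi(y)=(1-\kappa)/|y|$ for $|y|\ge1$ and $1-\kappa\le\chi\le1$ on $B_1$. The spike is $P:=\gamma\circ\chi$. It satisfies
\[
 |P|\le\delta_0/4\ \text{ on }B_{1+\kappa},\qquad \tau(P)=\gamma'(\chi)\,\Delta\chi=:h_0,\qquad\supp h_0\subset\overline{B_1}.
\]
With $w_0:=P-p$ we have $\|w_0\|_X+\|h_0\|_\infty\le C_1$ for a universal $C_1$. To make the linearization invertible, we let the source react to the solution:
\[
 F(w):=h_0+M\,\mathbf 1_{B_1}\,(w-w_0).
\]

\begin{lemma}\label{la:spike}
For large $M$, the data $p$, $w_0$, $F$ satisfy \textup{(II)}.
\end{lemma}
\begin{proof}
The linearization is $\Delta+b\cdot\nabla+c-M\mathbf 1_{B_1}$, with $|b|\lesssim\jp y^{-2}$ and $|c|\lesssim\jp y^{-4}$. This is a compact perturbation of the isomorphism $\Delta:X\to Y$, so it suffices to prove injectivity.

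Suppose there are kernel elements $\psi_M$ with $\|\nabla\psi_M\|_2=1$ for a sequence $M\to\infty$. Testing with $\psi_M$ gives
\[
 \frac12+M\int_{B_1}|\psi_M|^2\le C\int\jp y^{-4}|\psi_M|^2 .
\]
The right-hand side is weakly continuous on $\dot H^1(\R^3)$. Hence a weak limit $\psi$ is non-zero, vanishes on $B_1$, and is a Jacobi field along $P$ for $|y|>1$. Thus its second variation $Q(\psi)$ vanishes.

Drop the angular derivatives in $Q(\psi)$ and substitute $t=(1-\kappa)/|y|$. This gives
\[
 0=Q(\psi)\ge(1-\kappa)\int_{\Sp^2}\mathcal I\big(\psi(\cdot,\theta)\big)\,d\theta,
\]
where $\mathcal I$ is the index form of $\gamma$ on $[0,1-\kappa]$. For almost every $\theta$ the field $\psi(\cdot,\theta)$ vanishes at both end points. Since $\gamma$ minimizes on $[0,1]$, the form $\mathcal I$ is positive definite on such fields. So $\psi=0$, a contradiction.
\end{proof}

Fix such an $M\ge1$, and a number $\eps_1\le\min\{1/M,\delta_0/4\}$ which is small compared with $\eps$. Let $\delta_1$ be the corresponding number from Lemma~\ref{la:background}. For the resulting solutions $w$, the source $F(w)$ is supported in $\overline{B_1}$ and bounded by $C_1+1$.

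\subsection{The cloud and the fixed point}
By the choice of $\delta_0$ there is a universal $\Lambda$ such that every $b\in\R^n$ with $|b|\le C_1+1$ has a unique representation
\begin{equation}\label{eq:bary}
 b=\sum_{j=0}^n\vartheta_j\,q(w^{(j)}),\qquad\sum_{j=0}^n\vartheta_j=\Lambda,
\end{equation}
and such that $1\le\vartheta_j\le\Lambda$ in this representation.

Let $d>0$ be small. Consider the cubes $\mathcal Q$ of a grid of mesh $d$ which meet $B_1$. They lie in $B_{1+\kappa}$. In each cube choose $n+1$ points $y_i$, one for each core, such that the balls $B_{2c_0\Lambda d}(y_i)$ are disjoint and contained in the cube. Here $c_0>0$ is universal. Put
\[
 R:=c_0d^{-2},\qquad\rho:=s^{1/4}.
\]
We shall fix $d$ first, and then let $s$ be small. Let $\mathcal K$ be the closed convex set of all triples $(f,k,(V_i))$ with
\[
 f\in C(\overline{B_\rho}),\ \ |f|\le s^{1/5};\qquad k\in C(\overline{B_3}),\ \ \|k\|_Y\le\delta_1;\qquad V_i\in C^1(\overline{B_R}),\ \ [V_i]\le\delta_0 .
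\]
The functions $f$ and $k$ are extended by zero, and $[V_i]$ refers to the base point $0$. To each element of $\mathcal K$ we associate a map $u$, in three steps.

\paragraph*{The outer map.}
Since $v$ is non-degenerate, the inverse function theorem gives $v_f=v^z$ with $\tau(v_f)=f$ and $\|z\|_{\Zz}\le Cs^{1/5}$. Near $0$ these maps are bounded in $C^{1,1/2}$.

\paragraph*{The spike.}
Set $V(y):=v_f(sy)$ on $B_{\rho/s}$. With respect to $p$,
\[
 [V]\le C\big(\rho+s^{1/5}+s(\rho/s)^{5/4}\big)\le Cs^{1/16}.
\]
Let $w$ solve \eqref{eq:inner} for the spike, with the data $V$, $k$ and the radius $\rho/s$. Put $h:=F(w)$ and $\bar u:=V+w$. On $B_3$ the map $\bar u$ has universally bounded $C^1$-norm, and
\begin{equation}\label{eq:ubar}
 \tau(\bar u)=s^2f(s\,\cdot)+h+k\ \text{ on }B_3,\qquad|\bar u|\le\tfrac34\delta_0\ \text{ on }B_{1+\kappa}.
\end{equation}

\paragraph*{The cloud.}
Let $w_i$ solve \eqref{eq:inner} for the core assigned to $y_i$, with background $V_i$, radius $R$ and zero right-hand side. For each cube define the numbers $\vartheta_i$ by \eqref{eq:bary} with $b=\fint_{\mathcal Q}h$. Set
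\[
 \sigma_i:=\vartheta_id^3,\qquad W_i(y):=w_i\Big(\frac{y-y_i}{\sigma_i}\Big),\qquad \W:=\sum_iW_i-\Delta^{-1}h .
\]
Let $B^i:=B_{R\sigma_i}(y_i)$ and $\zeta^i:=\zeta_{R\sigma_i}(\cdot-y_i)$. The radius of $B^i$ lies between $c_0d$ and $c_0\Lambda d$, and $\Delta W_i$ is supported in $B^i$.

\begin{lemma}\label{la:cloud}
With a universal constant $C$,
\begin{align*}
 |\W|+|\nabla\W|&\le Cd\log(1/d)&&\text{outside }\textstyle\bigcup_i\frac12B^i,\\
 |\W-W_i|+|\nabla(\W-W_i)|&\le Cd\log(1/d)&&\text{on }2B^i .
\end{align*}
\end{lemma}
\begin{proof}
The function $\W$ is the sum over all cubes of the Newton potentials of
\[
 \sum_{y_i\in\mathcal Q}\Delta W_i-h\mathbf 1_{\mathcal Q}.
\]
This density is supported in $\mathcal Q$, and its $L^1$-norm is at most $Cd^3$. Its integral is $\sum\sigma_iq(w_i)-\int_{\mathcal Q}h=0$. At distance $t\ge d$ from $\mathcal Q$ its potential is therefore bounded by $Cd^4t^{-2}$, with gradient bounded by $Cd^4t^{-3}$. Summing over the cubes at distance at least $d$ from a given point, we get $Cd$ and $Cd\log(1/d)$, respectively.

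A bounded number of cubes remains, and for these we estimate each term separately. We have $|\Delta^{-1}(h\mathbf 1_{\mathcal Q})|+d|\nabla\Delta^{-1}(h\mathbf 1_{\mathcal Q})|\le Cd^2$. By \eqref{eq:decay}, also $|W_i|+d|\nabla W_i|\le Cd^2$ outside $\frac12B^i$.
\end{proof}

Now define
\begin{equation}\label{eq:ansatz}
 u(x):=v_f(x)+\zeta_\rho(x)\,w(x/s)+(\zeta_3\W)(x/s),\qquad\tilde u(y):=u(sy).
\end{equation}
On $B_3$ we have $\tilde u=\bar u+\zeta_3\W$, and $\zeta_3=1$ on all the cubes. With $w_s:=w(\cdot/s)$, set
\begin{align*}
 E_1&:=[\Delta,\zeta_\rho]w_s+\G(v_f+\zeta_\rho w_s)-\G(v_f)-\zeta_\rho^2\big(\G(v_f+w_s)-\G(v_f)\big)&&\text{on }B_\rho,\\
 E_2&:=[\Delta,\zeta_3]\W+\Big(1-\sum_i\zeta^i\Big)\G(\tilde u)+\sum_i\zeta^i\,\G(\tilde u-W_i)-\G(\bar u)&&\text{on }B_3,\\
 V_i'&:=(\tilde u-W_i)(y_i+\sigma_i\,\cdot)&&\text{on }B_R .
\end{align*}

\begin{lemma}\label{la:fixed}
If $d$ is small, and then $s$ is small, the map $(f,k,(V_i))\mapsto(-E_1,-E_2,(V_i'))$ has a fixed point in $\mathcal K$. At a fixed point, $u$ is conical and harmonic.
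\end{lemma}
\begin{proof}
The function $E_1$ vanishes on $B_{\rho/2}$. Outside this ball $|w_s|+\rho|\nabla w_s|\le Cs/\rho$. Hence $|E_1|\le Cs\rho^{-3}=Cs^{1/4}\le s^{1/5}$. Lemma~\ref{la:cloud} gives $\|E_2\|_Y\le Cd\log(1/d)\le\delta_1$. Together with \eqref{eq:ubar} it also gives
\[
 [V_i']\le\tfrac34\delta_0+Cd\log(1/d)+CR^{5/4}d^3\le\tfrac34\delta_0+Cd^{1/2}\le\delta_0 .
\]
So $\mathcal K$ is mapped into itself.

The map is continuous, since each step of the construction is. For fixed $d$ and $s$, the following Laplacians are bounded uniformly on $\mathcal K$: that of $v_f$ on $B_{2\rho}$, that of $w$ on $\R^3$, that of $\W-W_i$ on $2B^i$, and that of $\W$ outside $\bigcup_i\frac14B^i$. Thus $E_1$, $E_2$ and $\nabla V_i'$ are bounded in $C^{0,1/2}$, and the image is precompact. Schauder's theorem provides a fixed point.

At a fixed point, equation \eqref{eq:inner} for $w_i$ reads
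\[
 \Delta W_i=-\zeta^i\big(\G(\tilde u)-\G(\tilde u-W_i)\big).
\]
Moreover $f=-E_1$ vanishes on $B_{3s}$. With \eqref{eq:ubar} we get $\tau(\tilde u)=k+E_2=0$ on $B_3$, away from the singular points of the $W_i$. Outside $B_{3s}$, equation \eqref{eq:inner} for $w$ gives $\tau(u)=f+E_1=0$.

Near $\sing v$ we have $u=v^z$. Near a new singular point, $u$ is a rescaling of $U_j^z+V_i-V_i(a)$, where $\nabla V_i$ and $\Delta V_i$ are bounded. So $u$ is conical.
\end{proof}

\subsection{The estimates}
Let $u_s$ be the map given by Lemma~\ref{la:fixed}.

On $B^i$ the map $\tilde u$ is a rescaling of $V_i+w_i$, so its $g$-distance from $0$ is at most $\ell$. At all other points, $u_s(x)$ differs by at most $\eps_1+Cd\log(1/d)+o(1)$ from $P(x/s)$ or from $v(x)$. Since $\dist_g(0,P)\le\dist_g(0,p)\le\ell'$, this proves (a).

The new singular points lie in $B_{2s}$. Near each of them the oscillation of $u_s$ is at least the diameter of one of the finitely many spheres belonging to the cores. This proves (b).

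Outside $B_\rho$ we have $|u_s-v|\le Cs^{1/5}$. By \eqref{eq:decay}, \eqref{eq:ansatz} and Lemma~\ref{la:cloud},
\begin{equation}\label{eq:grad}
 |\nabla(u_s-v)|(x)\le\frac{Cs^{1/5}}{r(x)}+\frac1sG\Big(\frac xs\Big),\qquad G:=C_2\jp y^{-2}+\sum_i\mathbf 1_{B^i}|\nabla W_i|,
\end{equation}
where $r$ refers to $\sing v$ and $C_2$ is universal. The number of terms in the sum does not depend on $s$, so $G$ is bounded in $L^{3,\infty}$ independently of $s$.

On a ball of radius $t$ we have $\int|\nabla W_i|^2\le C\min\{t,d^3\}$ by \eqref{eq:decay}. Such a ball meets at most $C(1+\min\{t,1\}^3d^{-3})$ of the $B^i$. Hence, with a universal $C_3$,
\begin{equation}\label{eq:Gmorrey}
 \int_{B_t(y)}G^2\le C_3^2\min\{t,1\}\qquad\text{for all }y\in\R^3,\ t>0 .
\end{equation}
The $L^{3,\infty}$-norm of $s^{-1}G(\cdot/s)$ equals that of $G$, and its $L^2$-norm is at most $C_3s^{1/2}$. This proves (c).

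For (d), note that the first term on the right of \eqref{eq:grad} tends to $0$ in the Morrey norm. Consider a ball $B_t(x)$. If $t\ge s^{1/2}$, the second term contributes $o(1)$ by \eqref{eq:Gmorrey}. The same is true if $t<s^{1/2}$ and $|x|>2s^{1/2}$, since the second term is then bounded by $C_2$ on the ball. In the remaining case $B_t(x)\subset B_{3\sqrt s}$. Then $\nabla v$ contributes $o(1)$, and the second term contributes at most $C_3$. This proves (d), and with it Theorem~\ref{th:insert}.\qed

\section{The iteration: Proof of Theorem~\ref{th:main}}\label{s:iteration}
We first construct $u$ with values in $(\R^n,g)$, where $g$ is admissible. We may assume $K\ne\emptyset$. With $c:=\inf\omega$ define the norm
\[
 \|G\|_*:=\sup_{E\subset B_2,\ |E|>0}\ |E|^{-2/3}\,\omega\big((c/|E|)^{1/3}\big)^{-1/3}\int_E|G| .
\]
It has two properties.

First, $\|G\|_*\le1$ implies $t^3|E|\le\omega(t)$ for $E=\{|G|>t\}$. This is clear if $t^3|E|\le c$. Otherwise $t^3|E|\le\omega((c/|E|)^{1/3})\le\omega(t)$.

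Second, a family which is bounded in $L^{3,\infty}$ and tends to $0$ in $L^1$ also tends to $0$ in $\|\cdot\|_*$. Indeed, sets of small measure are controlled by the $L^{3,\infty}$-bound, since $\omega$ is unbounded, and all other sets by the $L^1$-norm. This applies to $\nabla(u_s-v)$ in Theorem~\ref{th:insert}.

Choose $A\ge1$ with $|\cdot|_g\le A|\cdot|$. Let $(x_k)_{k\ge1}$ be a sequence in $K$ which accumulates at every point of $K$, and put $D_k:=B_{2^{-k}}(x_k)$. We start with $u_0\equiv0$ on $B_{R_0}$, where $R_0=3$.

Suppose $u_{k-1}$ is conical and harmonic on $B_{R_{k-1}}$, with singular set in $B_2$ and $\dist_g(0,u_{k-1})\le\ell+1-2^{1-k}$. By Lemma~\ref{la:radius} it is non-degenerate on $B_{R_k}$ for some $R_k\in(2,R_{k-1})$. Apply Theorem~\ref{th:insert} on this ball, at a regular point in $D_k$, with $\eps=2^{-k}$. For small $s$ we obtain a conical harmonic map $u_k$ with $\dist_g(0,u_k)\le\ell+1-2^{-k}$ and
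\begin{gather}
 \sing u_k\subset\sing u_{k-1}\cup D_k,\qquad|u_k-u_{k-1}|\le2^{-k}\ \text{ outside }D_k,\label{eq:it1}\\
 \osc_{D_k}u_k\ge1/C_0,\qquad\|u_k-u_{k-1}\|_{W^{1,2}(B_2)}\le2^{-k}\min\{1,t_1,\dots,t_{k-1}\},\label{eq:it2}\\
 A\|\nabla(u_k-u_{k-1})\|_*\le2^{-k},\qquad\|\nabla u_k\|_{\Mor}\le C_0+1-2^{-k}.\label{eq:it3}
\end{gather}
Here $t_j>0$ is chosen after $u_j$, so small that every map within $L^2$-distance $t_j$ of $u_j$ has oscillation at least $1/(2C_0)$ on $D_j$.

By \eqref{eq:it2} the sequence converges strongly in $W^{1,2}(B_2)$. The limit $u$ is weakly harmonic, and $\osc_{D_k}u\ge1/(2C_0)$ for all $k$. Every neighbourhood of a point of $K$ contains some $D_k$, so $u$ is essentially discontinuous on $K$.

A point outside $K$ has a neighbourhood which meets only finitely many $D_k$. By \eqref{eq:it1}, $u$ is continuous there outside a finite set, and continuous weakly harmonic maps are smooth. The bounds on $\lambda_u$ and on the Morrey norm follow from \eqref{eq:it3}.

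It remains to pass to the closed manifold $\Nn$. The map $u$ satisfies $\dist_g(0,u)\le\ell+1$. By Theorem~\ref{th:cores}, there is therefore a Euclidean ball $B\subset\R^n$ which contains the values of $u$ for all $g$ close to $g_*$. Identify $3B$ with a coordinate ball in $\Nn$, and choose a metric on $\Nn$ which agrees with $g_*$ on $2B$. Every metric close to it agrees on $B$ with a small perturbation of $g_*$ supported in $2B$, and this perturbation is admissible. Theorem~\ref{th:main} follows.\qed

\appendix
\section{Some facts on conical harmonic maps}\label{s:linear}
Let $u$ be conical and harmonic on $D$, and let $\dot H_0^1(D)$ be the completion of $C_0^\infty(D,\R^n)$ in the norm $\|\nabla\psi\|_2$. The linearization of $\tau$ at $u$ is the Jacobi operator
\[
 \Ll\psi=\Delta\psi+2\Gamma(u)(\partial_\alpha u,\partial_\alpha\psi)+\partial_\psi\Gamma(u)(\partial_\alpha u,\partial_\alpha u).
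\]
The second variation $Q(\psi,\psi')=-\int g(\Ll\psi,\psi')$ is symmetric. Since $|\nabla u|\lesssim r^{-1}\jp x^{-2}$, Hardy's inequality shows that it is bounded on $\dot H^1_0(D)$.

Near $a\in S$ the corresponding operator for the cone $\Phi_a(\theta_a)$ is
\[
 \Ll_a=\partial_r^2+2r^{-1}\partial_r-r^{-2}J_a,
\]
where $J_a\ge0$ is the Jacobi operator of $\Phi_a$. The two operators satisfy
\begin{equation}\label{eq:LLa}
 |(\Ll-\Ll_a)\psi|\lesssim r^{\mu-2}\big(|\psi|+r|\nabla\psi|\big).
\end{equation}

\begin{lemma}[G\aa rding inequality]\label{la:garding}
For $\psi\in\dot H_0^1(D)$,
\[
 \int|\nabla\psi|^2\le CQ(\psi)+C\int\jp x^{-4}|\psi|^2,
\]
and the last integral is weakly continuous. This remains true if the spheres $\Phi_a$ only satisfy $J_a\ge0$.
\end{lemma}
\begin{proof}
Let $\psi$ be supported near $a$, and let $Q_a$ be the form of $\Ll_a$. From $J_a\ge0$ and Hardy's inequality,
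\[
 Q_a(\psi)\gtrsim\int|\partial_r\psi|^2\gtrsim\int r^{-2}|\psi|^2 .
\]
We also have $Q_a(\psi)\ge c\int|\nabla\psi|^2-C\int r^{-2}|\psi|^2$. Together these give $Q_a(\psi)\gtrsim\int|\nabla\psi|^2$. The coefficients of $Q$ and $Q_a$ differ by a relative error $O(r^\mu)$, so the same holds for $Q$ if the support is small. For $\psi$ supported away from $S$ the claim follows from $|\nabla u|\lesssim\jp x^{-2}$.

For a partition of unity with $\sum\phi_j^2=1$ we have $Q(\psi)=\sum Q(\phi_j\psi)-\sum\int|\nabla\phi_j|^2|\psi|_g^2$, which combines the two cases. Weak continuity follows from Hardy's inequality and Rellich's theorem.
\end{proof}

\begin{lemma}\label{la:iso}
If $Q$ has trivial kernel on $\dot H_0^1(D)$, then $u$ is non-degenerate.
\end{lemma}
\begin{proof}
Decrease $\mu$ so that $\mu(\mu+1)$ lies below the positive eigenvalues of all $J_a$. By strict stability, the derivative of \eqref{eq:chart} identifies $\Zz$ with the space of fields
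\begin{equation}\label{eq:fields}
 \sum_a\eta_a\psi_a(\theta_a)+\psi',\qquad\psi_a\in\ker J_a,\quad\psi'\in X_0 .
\end{equation}
These belong to $\dot H_0^1(D)$, and points have zero capacity. So $\Ll$ is injective on them.

Let $f\in Y$. By Hardy's inequality $f$ is a bounded functional on $\dot H_0^1(D)$. By Lemma~\ref{la:garding} and the Fredholm alternative there is $\psi\in\dot H_0^1(D)$ with $\Ll\psi=f$. We have to show that $\psi$ is of the form \eqref{eq:fields}. By $W^{2,q}$-estimates, $\psi\in C^1(\overline D\setminus S)$.

If $D=\R^3$, Hardy's inequality and interior estimates on dyadic annuli give $|\psi|+|x||\nabla\psi|\lesssim|x|^{-1/2}$ for large $|x|$. Then $\Delta\psi=O(|x|^{-13/4})$, and the Newton potential yields $|\psi|+|x||\nabla\psi|\lesssim|x|^{-1}$.

Near $a$, write $\psi=O_1(r^\beta)$ for $|\psi|+r|\nabla\psi|\lesssim r^\beta$. The same argument as at infinity gives $\psi=O_1(r^{-1/2})$. For $-\frac12\le\beta<\beta'\le\mu$ with $\beta'\neq0$ we claim that
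\begin{equation}\label{eq:improve}
 \psi=O_1(r^\beta),\quad\Ll_a\psi=O(r^{\beta'-2})\quad\Longrightarrow\quad\psi=\psi_a+O_1(r^{\beta'})\ \text{ for some }\psi_a\in\ker J_a .
\end{equation}
Indeed, in the variable $t=\log r$ the equation reads $\psi_{tt}+\psi_t-J_a\psi=O(e^{\beta't})$. Each eigenvalue of $J_a$ gives two characteristic exponents. The smaller one is at most $-1$, so the corresponding homogeneous solutions are excluded by the bound on $\psi$. The larger one is $0$ on $\ker J_a$, and exceeds $\mu$ otherwise. Variation of constants gives \eqref{eq:improve} in the norm of $L^2(\Sp^2)$, and interior estimates give the pointwise bound.

By \eqref{eq:LLa}, $\psi=O_1(r^\beta)$ with $\beta\le0$ implies $\Ll_a\psi=O(r^{\beta+\mu-2})$. After finitely many applications of \eqref{eq:improve} we reach $\psi=O_1(1)$, and then $\psi=\psi_a+O_1(r^\mu)$. The equation finally gives $\Delta(\psi-\psi_a)=O(r^{\mu-2})$.
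\end{proof}

\begin{lemma}\label{la:radius}
Let $D=B_R$ and $S\subset B_{R'}$ with $R'<R$. Then $u$ is non-degenerate on $B_\rho$ for all but finitely many $\rho\in(R',R)$.
\end{lemma}
\begin{proof}
Let $\rho_1<\dots<\rho_k$ be exceptional radii. By Lemma~\ref{la:iso} there are non-zero Jacobi fields $\psi_j\in\dot H_0^1(B_{\rho_j})$, which we extend by zero. By unique continuation \cite{Aro57}, $\psi_j$ does not vanish on any open subset of $B_{\rho_j}$. So the $\psi_j$ are linearly independent. For $i\le j$ we have $Q(\psi_j,\psi_i)=0$, so $Q$ vanishes on their span. By Lemma~\ref{la:garding}, $Q$ is positive definite on a subspace of finite codimension in $\dot H_0^1(B_R)$. This bounds $k$.
\end{proof}

\end{document}
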